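\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{On pseudolinear types in simple theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{subclaim}[theorem]{Subclaim}

\def\proof{\noindent\textbf{Proof:} }
\def\qed{\hfill$\Box$\medskip}
\def\CC{{\cal C}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Lstp}{Lstp}

\begin{document}
\maketitle

\begin{abstract}
We prove the pseudolinearity conjecture: in a simple theory, a type of $SU$-rank 1 is either
1-based or has plane curves whose canonical bases have arbitrarily large rank. Likewise, every
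pseudolinear regular type is locally modular. Neither countability nor elimination of
hyperimaginaries is assumed. The results follow from a dichotomy for pregeometries whose proof
does not use the group configuration. It also applies to every first order theory in which
algebraic closure has the exchange property.
\end{abstract}

\section{Introduction}
A plane curve in a type $p$ of rank 1 is the type of a pair of realizations of $p$ that has rank 1
over some parameters. The rank of its canonical base is the dimension of the family in which the
curve moves. The type $p$ is \emph{linear} if this dimension never exceeds 1, and
\emph{pseudolinear} if it has some finite bound. A basic theorem of geometric stability theory, due
to Hrushovski [H] (see also Buechler [B]), says that pseudolinear minimal types are linear. The
usual proof [P, Chapter 5] turns a family of maximal dimension into a group acting on a minimal
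set, and then finds a field.

The corresponding statement for simple theories is known as the pseudolinearity conjecture. Both
steps of the stable proof cause difficulties there. The group configuration of Ben-Yaacov,
Toma\v si\'c and Wagner [BTW] yields only an almost hyperdefinable group, and the classification of
actions on a minimal set depends on stability. Toma\v si\'c and Wagner [TW] proved the conjecture
for finitely based regular types in $\omega$-categorical simple theories. Their theorem is an
ingredient in the proof of Koponen's conjecture by Baldwin, Freitag and Mutchnik [BFM]. Vassiliev
[V1] reformulated pseudolinearity in terms of generic pairs. To our knowledge the general case has
remained open, even for theories of $SU$-rank 1.

In rank 1, linearity is equivalent to 1-basedness, by de Piro and Kim [dPK] and Vassiliev [V0]. So
the conjecture concerns what a failure of 1-basedness forces. Shami's dichotomies [S0, S1], which
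drive his work on unidimensional theories, give a topological answer to that question: in a
hypersimple theory with a projection-closed family of topologies, the types internal to a given
type of rank 1 are essentially 1-based unless there is an unbounded open set of finite rank.

Here we give a geometric answer by proving the conjecture. Theorem \ref{pseudo} establishes it for
types of $SU$-rank 1 and for regular types in all simple theories. Theorem \ref{internal} sharpens
it: if a Lascar strong type $p$ of rank 1 is not 1-based, then every non-algebraic almost
$p$-internal type contains curves through arbitrarily many independent points. We deduce that a
simple theory which is unidimensional or of finite rank is 1-based as soon as it is $k$-based for
some $k$. The main step, Theorem \ref{main}, does not use simplicity. In Section 4 we apply it to
arbitrary theories with exchange, where no substitute is available for the trichotomy theorem that
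governs the o-minimal case [PS].

The idea can be seen in a field. Take the lines $z=\alpha y+\beta$ and let $\alpha,\beta$ be affine
functions of $x$. This gives a family of surfaces with four parameters. If every line of the
$(x,y)$-plane lifted to a line on such a surface, then three points would determine the surface.
So the lifts must be more complicated than lines. In general, from a family of curves of maximal
dimension $k\geq 2$ we build a surface that needs $2k$ parameters. We then sweep it out by curves
and find that $2k-1$ parameters suffice.

Section 2 uses only the elementary theory of pregeometries. For simple theories we follow [W]. In
Sections 3 and 4 we work in a monster model $\CC=\CC^{eq}$ of a complete theory $T$, in a language
of any cardinality.

\section{The dichotomy}

\begin{definition}\em
A \emph{pregeometry with extension} is a pregeometry $(D,\cl)$ together with a group $G$ of
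automorphisms of it, such that for every finite $A\subseteq D$ and every $a\notin\cl(A)$, the orbit
of $a$ under the pointwise stabilizer $G_A$ has infinite dimension.
\end{definition}

Fix such a pregeometry. In this section \textbf{all parameter sets and tuples are finite} and are
taken from $D$. A \emph{conjugate} of a tuple $z$ over $A$ is an image of $z$ under $G_A$. We say
that $z$ is independent from $B$ over $A$ if $\dim(z/AB)=\dim(z/A)$. Every tuple has a conjugate
over $A$ that is independent from a given $B$ over $A$: move the elements of a basis of the tuple
over $A$ one at a time. Conjugates $z_1,\dots,z_n$ of $z$ over $A$ are called \emph{independent} if
$\dim(z_1\dots z_n/A)=n\dim(z/A)$.

\begin{definition}\label{curve}\em
Let $a,b\in D$ and let $c$ be a tuple. We call $(a,b;c)$ a \emph{curve over $A$} if
$\dim(ab/Ac)=1$ and, for every $B\supseteq A$,
$$\dim(ab/B)=\dim(ab/Bc)=1\quad\Longrightarrow\quad c\subseteq\cl(B).\eqno(*)$$
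It is a \emph{$k$-curve} if moreover $\dim(c/A)=k$.
\end{definition}

The definition is symmetric in $a$ and $b$. Condition $(*)$ says that $c$ behaves like a canonical
base. Our main result is the following.

\begin{theorem}\label{main}
In a pregeometry with extension, either there is no $k$-curve with $k\geq 2$ over any set, or for
every $k$ there is a $k$-curve over some set.
\end{theorem}

The proof needs two preparations.

\begin{lemma}\label{basic}
Let $(a,b;c)$ be a $k$-curve over $A$.\\
1) If $A'\supseteq A$ and $\dim(ab/A'c)=1$, then $(a,b;c)$ is a curve over $A'$. If $A'$ is
independent from $abc$ over $A$, it is a $k$-curve over $A'$.\\
2) If $j\leq k$ and $z_1,\dots,z_j$ are independent conjugates of $ab$ over $Ac$, then
$\dim(z_1\dots z_j/A)=2j$ and $\dim(c/Az_1\dots z_j)=k-j$.\\
3) If $k\geq 2$, then $a,b\notin\cl(Ac)$, and so $\cl(Aca)=\cl(Acb)$.
\end{lemma}

\proof 1) is immediate. For 2), suppose $\dim(z_i/Az_{<i})<2$ for some $1\leq i\leq j$. Then
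$\dim(z_i/Az_{<i})=\dim(z_i/Acz_{<i})=1$, so $c\subseteq\cl(Az_{<i})$ by $(*)$. Hence
$2(i-1)\geq\dim(z_{<i}/A)=k+i-1$, contrary to $i\leq k$. This proves the first equality, and the
second follows from $\dim(cz_1\dots z_j/A)=k+j$. For 3), if $a\in\cl(Ac)$ then $(*)$ applies to
$B=Aa$ and gives $k\leq 1$. The same holds for $b$.\qed

Next we produce curves. We imitate the familiar way of recovering a canonical base from an initial
segment of a Morley sequence.

\begin{proposition}\label{exist}
Let $A\subseteq C$, $a\notin\cl(C)$ and $b\in\cl(Ca)$, and let $E$ be any set. Then there are
$A'\supseteq A$, independent from $CEab$ over $A$, and $c\subseteq\cl(A'C)$ such that $(a,b;c)$ is
a curve over $A'$ and $b\in\cl(A'ca)$.
\end{proposition}

\proof Call a pair $(A',c)$ \emph{admissible} if $A'\supseteq A$ is independent from $Cab$ over
$A$, $c\subseteq\cl(A'C)$ and $b\in\cl(A'ca)$. For such a pair $a\notin\cl(A'C)$, so
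$\dim(ab/A'c)=1$. The pair $(A,C)$ is admissible. Choose an admissible pair with $m=\dim(c/A')$
least. After conjugating it over $Cab$, we may assume that $A'$ is independent from $CEab$ over
$A$.

To verify $(*)$, let $B\supseteq A'$ satisfy $\dim(ab/B)=\dim(ab/Bc)=1$. Then $a\notin\cl(Bc)$ and
$b\in\cl(Ba)$. Replacing $B$ by a conjugate over $A'cab$, we may assume that $B$ is independent
from $C$ over $A'cab$. Then $B$ is independent from $Cab$ over $A'c$, so $a\notin\cl(BCc)$.

Let $a_0b_0,\dots,a_mb_m$ be independent conjugates of $ab$ over $BCc$, and put
$\bar a=a_0\dots a_m$. The $a_i$ are independent over $BCc$, and all the $b_i$ lie in
$\cl(A'\bar ac)$. As $\dim(c/A')=m$, some $b_i$ lies in $\cl(A'\bar ab_{<i})$. The tuple $a_{>i}$
is independent over $A'a_{\leq i}b_{\leq i}$, so in fact $b_i\in\cl(A'a_{\leq i}b_{<i})$.
Conjugating over $BCc$, we may assume $a_ib_i=ab$.

Put $s=a_{<i}$ and $t=b_{<i}$. Then $s$ is an independent tuple over $BCcab$, and
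$$t\subseteq\cl(A'sc)\cap\cl(Bs),\qquad b\in\cl(A'sta).$$
Thus $(A's,t)$ is admissible, and $\dim(t/A's)\geq m\geq\dim(c/A's)$. It follows that
$c\subseteq\cl(A'st)\subseteq\cl(Bs)$. Since $s$ is independent over $Bc$, we get
$c\subseteq\cl(B)$.\qed

\noindent\textbf{Proof of Theorem \ref{main}} By Lemma \ref{basic}, a $k$-curve becomes a
$(k-j)$-curve when $j$ further independent conjugates of its pair are added to the base. So it is
enough to derive a contradiction from the assumption that there is a \emph{largest} $k$ for which a
$k$-curve exists, and that $k\geq 2$. Fix a $k$-curve $(y,z;e)$ over a set $A_0$.

\begin{subclaim}\label{setup}
There are a set $A\supseteq A_0$, elements $x,b_1,b_2$ and tuples $c_0,c_1,c_2,f$ such that:\\
(a) $(y,z;e)$ is a curve over $A$, $z\in\cl(Aey)$ and $\cl(Ae)=\cl(Ab_1b_2)$;\\
(b) $(x,y;c_0)$, $(x,b_1;c_1)$ and $(x,b_2;c_2)$ are $k$-curves over $A$, and
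$$\dim(xc_0c_1c_2/A)=3k+1;$$
(c) $(x,z;f)$ is a curve over $A$, $f\subseteq\cl(Ac_0c_1c_2)$ and $z\in\cl(Afx)$.
\end{subclaim}

\proof Choose pairs $a_ib_i$ ($1\leq i\leq k+1$) which, together with $yz$, are independent
conjugates of $yz$ over $A_0e$. By Lemma \ref{basic}, $e$ has dimension $k-j$ over $A_0$ and any
$j\leq k$ of these $k+2$ pairs. Moreover, each coordinate of a pair lies outside the closure of
$A_0e$ and the other pairs, and the two coordinates have the same closure over $A_0e$. Put
$$A_1=A_0\cup\{a_1,a_2\}\cup\{a_i,b_i\mid 4\leq i\leq k+1\},\qquad C=A_1\cup\{a_3,b_3,z\}.$$
The set $A_1$ contains $k-2$ of the pairs and $C$ contains $k-1$ of them. Therefore
$$\dim(e/A_1)=2,\qquad \cl(A_1e)=\cl(A_1b_1b_2),\qquad y\notin\cl(A_1e),$$
$$\dim(e/C)=1,\qquad \cl(Ce)=\cl(Cy)=\cl(Cb_1)=\cl(Cb_2).$$

Let $xc_0$ be a conjugate of $ze$ over $A_0y$ that is independent from $Ceb_1b_2$ over $A_0y$. Then
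$(x,y;c_0)$ is a $k$-curve over $A_0$, and $\dim(xyb_1b_2/A_1)=4$. As $y\notin\cl(C)$, the set $C$
is independent from $xyc_0$ over $A_0$. In particular $x\notin\cl(Cc_0)$, while
$b_1,b_2\in\cl(Cc_0x)$.

Apply Proposition \ref{exist} to the pair $xb_1$ and the sets $A_1\subseteq Cc_0$, obtaining $A_2$
and $c_1$. Apply it again to $xb_2$ and $A_2\subseteq A_2Cc_0$, obtaining $A_3$ and $c_2$. Each time
let $E$ contain everything chosen so far. Then $A_3$ is independent from $Cexyb_1b_2c_0$ over
$A_1$. For $i=1,2$, the triple $(x,b_i;c_i)$ is a curve over $A_3$, with
$c_i\subseteq\cl(A_3Cc_0)$ and $b_i\in\cl(A_3c_ix)$.

For $B=A_3Cc_i$ we have $x\notin\cl(Bc_0)$ and $y\in\cl(Cb_i)\subseteq\cl(Bx)$. So $(*)$ for
$(x,y;c_0)$ gives $c_0\subseteq\cl(B)$. Hence
$$\dim(c_i/A_3)\geq\dim(c_0/A_3C)=k.$$
By the maximality of $k$, all three curves in (b) are $k$-curves over $A_3$.

Write $b_0=y$. By Lemma \ref{basic}, $\dim(c_i/A_3xb_i)=k-1$ for $i=0,1,2$. For $i=0,1,2$ in turn,
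replace $c_i$ by a conjugate over $A_3xb_i$ that is independent from $b_0b_1b_2c_{<i}$ over
$A_3xb_i$. We still have three $k$-curves over $A_3$, and now
$$\dim(xc_0c_1c_2/A_3)=\dim(xb_0b_1b_2c_0c_1c_2/A_3)=4+3(k-1)=3k+1.$$
Thus $x\notin\cl(A_3c_0c_1c_2)$, while $z\in\cl(A_3b_1b_2y)\subseteq\cl(A_3c_0c_1c_2x)$. A last
application of Proposition \ref{exist}, to $xz$ and $A_3\subseteq A_3c_0c_1c_2$, gives $A$ and $f$
as in (c). We take $A$ independent over $A_3$ from everything chosen before, so (a) and (b) hold as
well.\qed

Put $d=c_1c_2$ and $w=(x,y,z)$. By Subclaim \ref{setup},
$$\dim(d/A)=2k,\qquad\dim(xy/Ad)=2,\qquad e\subseteq\cl(Adx),\qquad z\in\cl(Adxy),$$
and $(x,y;c_0)$ is a $k$-curve over $Ad$. So $w$ is a generic point of a surface with parameter
$d$. We first show that this surface determines $d$.

\begin{subclaim}\label{lower}
If $B\supseteq A$, $\dim(xy/Bd)=2$ and $z\in\cl(Bxy)$, then $d\subseteq\cl(B)$.
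\end{subclaim}

\proof We have $y\notin\cl(Bxe)$, so $\dim(yz/Bx)=\dim(yz/Bxe)=1$. By $(*)$ for $(y,z;e)$, we get
$e\subseteq\cl(Bx)$, and so $b_1,b_2\in\cl(Bx)$. Thus $\dim(xb_i/B)=\dim(xb_i/Bc_i)=1$ for $i=1,2$.
By $(*)$ for $(x,b_i;c_i)$, we get $c_i\subseteq\cl(B)$.\qed

Now we sweep out the surface by curves. Choose $w_j=(x_j,y_j,z_j)$ such that $w,w_1,\dots,w_k$ are
independent conjugates of $w$ over $Adc_0f$. Note that $\dim(w/Adc_0f)=1$. Let $c'f'$ be a
conjugate of $c_0f$ over $Adw$ that is independent from $c_0w_1\dots w_k$ over $Adw$. Put
$$B=Ac'f'w_1\dots w_{k-1}.$$

\begin{subclaim}\label{generic}
$\dim(B/Ad)=3k-2$ and $\dim(x_ky_k/Bd)=2$.
\end{subclaim}

\proof Since $\dim(c'/Adw)=\dim(c_0/Adxy)=k-1$, we have
$$\dim(c_0ww_1\dots w_kc'/Ad)=k+(k+1)+(k-1)=3k.$$
We claim that this whole tuple lies in $Z=\cl(Adc'x_1y_1\dots x_ky_k)$. Each $z_j$ lies in $Z$,
and $c_0\subseteq Z$ by Lemma \ref{basic}(2). If $xy\not\subseteq\cl(Adc'c_0)$, then
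$\dim(xy/Adc')=\dim(xy/Adc'c_0)=1$, so $c_0\subseteq\cl(Adc')$ by $(*)$. This is impossible, as
$\dim(c_0/Adc'w)=k-1>0$. So $w\subseteq Z$, and the claim follows.

Thus $\dim(c'x_1y_1\dots x_ky_k/Ad)=3k$. As $\dim(c'/Ad)=k$, the $2k$ elements $x_j,y_j$ are
independent over $Adc'$. Finally, $f'\subseteq\cl(Adc')$, so
$\cl(Bd)=\cl(Adc'x_1y_1\dots x_{k-1}y_{k-1})$. Both equalities follow.\qed

\begin{subclaim}\label{upper}
$\dim(B/A)\leq 5k-3$ and $z_k\in\cl(Bx_ky_k)$.
\end{subclaim}

\proof By the maximality of $k$, we have $\dim(f/A)\leq k$. Hence
$$\dim(B/A)\leq k+k+3(k-1)=5k-3.$$
The $k$ elements $x,x_1,\dots,x_{k-1}$ are independent over $Ac_0f$. So Lemma \ref{basic}(2)
applies to both $(x,y;c_0)$ and $(x,z;f)$, and gives
$$c_0f\subseteq\cl(Aww_1\dots w_{k-1})\subseteq\cl(Bw).$$
Therefore $\dim(w_k/Bw)\leq\dim(w_k/Ac_0f)=1$. Also $\dim(w/B)\leq\dim(w/Ac'f')=1$. So
$\dim(w_k/B)\leq 2$. Since $\dim(x_ky_k/B)=2$ by Subclaim \ref{generic}, we get
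$z_k\in\cl(Bx_ky_k)$.\qed

As $w_k$ is a conjugate of $w$ over $Ad$, Subclaim \ref{lower} holds for $w_k$ too. By the last two
subclaims it applies to $B$, so $d\subseteq\cl(B)$. But then
$$\dim(B/A)=\dim(d/A)+\dim(B/Ad)=2k+(3k-2)=5k-2,$$
contradicting Subclaim \ref{upper}. This proves the theorem.\qed

\section{Simple theories}
In this section $T$ is simple, and canonical bases and bounded closures are hyperimaginary. We
treat two cases together.

\medskip
\noindent (I) $p$ is a partial type of $SU$-rank 1, $w$ is $SU$-rank, and $\Cl=\bdd$.

\noindent (II) $p$ is a regular type, $w$ is $p$-weight, and $\Cl$ is $p$-closure: $e\in\Cl(B)$ if
every extension of $\tp(e/B)$ is orthogonal to $p$.

\medskip
\noindent We suppress the domain of $p$, so all types, closures and automorphisms are taken over
it. Let $D$ be the set of realizations of $p$, and let $\cl(A)=\Cl(A)\cap D$. A set $B$ is
\emph{closed} if $B=\Cl(B)$; in case (II) closed sets need not be small. We use the following
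standard facts [W, Sections 3.5, 5.1 and 5.2].

\begin{fact}\label{weight}
1) $(D,\cl)$ is a pregeometry, and its dimension function is $w$.\\
2) On tuples from $D$ and canonical bases of their types, $w$ is additive, does not increase when
parameters are added, and is unchanged in non-forking extensions. Moreover,
$w(e/B)=w(e/\Cl(B))$, and $w(e/B)=0$ iff $e\in\Cl(B)$.\\
3) If $z$ is a finite tuple from $D$, $B$ is closed, $B'\supseteq B$ and $w(z/B')=w(z/B)$, then
$\tp(z/B')$ does not fork over $B$.
\end{fact}

For 3), a basis $s$ of $z$ over $B$ is independent from $B'$ over $B$, and independence passes to
closures. Taking non-forking extensions shows that $(D,\cl)$, with the automorphism group of $\CC$,
is a pregeometry with extension.

\begin{definition}\em
A \emph{plane curve} of $p$ is a type $\Lstp(ab/B)$ with $a,b\in D$, $B$ closed and $w(ab/B)=1$.
Its \emph{dimension} is $w(\Cb(ab/B))$. We say that $p$ is \emph{pseudolinear} if these dimensions
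have a finite bound, and \emph{linear} if they are all at most 1.
\end{definition}

\begin{theorem}\label{pseudo}
Let $T$ be any simple theory and let $p$ be as in (I) or (II). If $p$ is pseudolinear, then $p$ is
linear, and $\Cb(z/B)\in\Cl(z)$ for every finite tuple $z$ from $D$ and every closed $B$. That is,
$p$ is 1-based in case (I) and locally modular in case (II).
\end{theorem}

We first check that canonical bases satisfy the analogue of $(*)$.

\begin{lemma}\label{cb}
Let $z$ be a finite tuple from $D$, let $B$ be closed and let $e=\Cb(z/B)$. If
$w(z/B')=w(z/B'e)=w(z/e)$, then $e\in\Cl(B')$. In particular, $w(e)$ is finite.
\end{lemma}

\proof By Fact \ref{weight}(3), $\tp(z/\Cl(B'e))$ forks neither over $\Cl(e)$ nor over $\Cl(B')$.
Since $\Cl(e)\subseteq B$, it does not fork over $e$. So its canonical base is interbounded with
$e$ and lies in $\Cl(B')$.

Now let $(z_i\mid i<\omega)$ be a Morley sequence in $\Lstp(z/e)$. Since $e$ is definable over this
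sequence and $\cl$ has finite character, $w(z_n/z_{<n})=w(z/e)$ for some $n$. By the first part,
$e\in\Cl(z_{<n})$, so $w(e)$ is finite.\qed

\noindent\textbf{Proof of Theorem \ref{pseudo}} Suppose $(a,b;c)$ is a $k$-curve over $A$ in the
sense of Definition \ref{curve}. Let $e=\Cb(ab/\Cl(Ac))$, and let $\bar z$ consist of $k$
independent realizations of $\tp(ab/Ace)$. Then $w(\bar z/Ace)=w(\bar z/e)=k$, and $w(\bar z)=2k$
by Lemma \ref{basic}(2). Hence $w(e)\geq k$. So pseudolinearity bounds $k$, and by Theorem
\ref{main} there are no $k$-curves with $k\geq 2$.

Let $\Lstp(ab/B)$ be a plane curve with canonical base $e$, where without loss $a\notin\Cl(e)$.
Take a Morley sequence $z_i=a_ib_i$ in $\Lstp(ab/e)$, and let $n$ be least with $w(z_n/z_{<n})=1$.
Then $w(z_{<n})=2n$ and, by Lemma \ref{cb}, $e\in\Cl(z_{<n})$. So $w(e)=2n-n=n$.

Put $A=a_{<n}$ and $c=b_{<n}$, so that $\Cl(Ac)=\Cl(Ae)$. If $B'\supseteq A$ and
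$w(z_n/B')=w(z_n/B'c)=1$, then Lemma \ref{cb} gives $e\in\Cl(B')$, and so $c\subseteq\Cl(B')$. Thus
$(a_n,b_n;c)$ is an $n$-curve over $A$. Hence $n\leq 1$, and $p$ is linear.

The passage from linearity to the last assertion is known in rank 1 [dPK, V0]. We give an argument
that covers both cases. Let $e=\Cb(z/B)$ and use induction on $n=w(z/e)$. If $n=0$, apply Lemma
\ref{cb} with $B'=z$. Otherwise write $z=(s,u,t)$, where $u$ is a single element and $su$ is a
basis of $z$ over $e$. For each coordinate $t_j$ of $t$, let $e_j=\Cb(ut_j/\Cl(es))$. Then
$t_j\in\Cl(e_ju)$, and $w(e_j)\leq 1$ by linearity. We also have $e_j\in\Cl(ut_j)$. This follows
from additivity if $w(ut_j)=2$, and from Lemma \ref{cb} with $B'=\emptyset$ otherwise.

Let $u't'$ realize the type of $ut$ over $e$, $s$ and all the $e_j$, with $u'\notin\Cl(ez)$. Then
$t_j'\in\Cl(e_ju')$ and $e_j\in\Cl(u't_j')$, so
$$t'\subseteq\Cl(esu')\cap\Cl(zu'),\qquad t\subseteq\Cl(uu't').$$
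As $w(st'/eu')=n-1$, the induction hypothesis applies to $e'=\Cb(st'/\Cl(eu'))$ and gives
$e'\in\Cl(st')\subseteq\Cl(zu')$. Now $t'\subseteq\Cl(e's)$, so $z\subseteq\Cl(e'u'su)$. Therefore
$w(z/e'u')=w(z/ee'u')=n$. By Lemma \ref{cb}, $e\in\Cl(e'u')\subseteq\Cl(zu')$. Since
$u'\notin\Cl(ez)$, additivity gives $e\in\Cl(z)$.\qed

We now draw consequences for types built from types of rank 1. Recall Wagner's theorem [W1].

\begin{fact}\label{analyzable}
In a simple theory, a type that is analyzable in a family of 1-based partial types is 1-based. In
particular, this holds for a type that is almost internal in such a family.
\end{fact}

\begin{theorem}\label{internal}
Let $T$ be any simple theory and let $p$ be a Lascar strong type of $SU$-rank 1. Then one of the
following holds.\\
1) Every almost $p$-internal type is 1-based.\\
2) For every non-algebraic almost $p$-internal type $\tp(d/A)$ of a finite tuple and every $n$,
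there is $B\supseteq A$ such that $SU(d/B)=1$ and the first $n$ terms of a Morley sequence in
$\Lstp(d/B)$ are independent over $A$.
\end{theorem}

\proof Assume that 1) fails, and let $n\geq 2$. By Fact \ref{analyzable}, $p$ is not 1-based. By
the proof of Theorem \ref{pseudo} and by Theorem \ref{main}, there is an $n$-curve $(a,b;c)$ over
some finite $A_0\subseteq D$. Put $E=A_0c$ and $m=SU(E)$. Then $a$ and $b$ are independent, they
are interalgebraic over $E$, and $SU(E/ab)=m-1$.

Choose $A'\supseteq A$ independent from $d$ over $A$, and a tuple from $D$ over which, together
with $A'$, the tuple $d$ is algebraic. Add to $A'$ a basis of that tuple over $A'd$. Then $A'$ is
still independent from $d$ over $A$, and $d$ is interalgebraic over $A'$ with a tuple
$\bar u=u_1\dots u_r$ from $D$ that is independent over $A'$.

Each $u_i$ has the Lascar strong type of $b$. By the independence theorem there is $x\in D$,
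independent from $A'd$, with $\tp(xu_i)=\tp(ab)$ for all $i$. Choose $E_i$ with
$\tp(xu_iE_i)=\tp(abE)$, independent from $A'dE_{<i}$ over $xu_i$. Put $B=A'E_1\dots E_r$. Then
$$SU(x\bar uE_1\dots E_r/A')=r+1+r(m-1)=rm+1,$$
and $x$ is interalgebraic over $B$ with each $u_i$. So the $E_i$ are independent over $A'$, each of
rank $m$ over $A'$, and $SU(x/B)=SU(d/B)=1$.

Let $(x^j\bar u^jd^j\mid 1\leq j\leq n)$ begin a Morley sequence in $\Lstp(x\bar ud/B)$. Put
$\bar x=x^1\dots x^n$ and $v_i=u_i^1\dots u_i^n$. By Lemma \ref{basic}(2), $SU(v_i/\bar x)=n$.
Also $v_i\subseteq\acl(E_i\bar x)$, and over $\bar x$ the set $E_i$ is independent from $A'$
together with the other $E_l$. So $SU(v_1\dots v_r/A'\bar x)=rn$. Thus $d^1,\dots,d^n$ are
independent over $A'$. Each $d^j$ is independent from $A'$ over $A$, so they are independent over
$A$.\qed

Say that $T$ is \emph{$k$-based} if the canonical base of every Lascar strong type is bounded over
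the first $k$ terms of any Morley sequence in it.

\begin{corollary}
Let $T$ be a simple theory in which every non-algebraic type is non-orthogonal to a type of
$SU$-rank 1. For example, $T$ may be unidimensional, or all its types may have finite $SU$-rank. If
$T$ is $k$-based for some $k$, then $T$ is 1-based.
\end{corollary}

\proof Let $p$ be a type of rank 1, and work over its domain. Let $e$ be the canonical base of a
plane curve, and let $\bar z$ consist of $k$ terms of a Morley sequence in that curve. Then
$e\in\bdd(\bar z)$, so $SU(e)=SU(\bar z)-k\leq k$. By Theorem \ref{pseudo}, $p$ is 1-based. By the
hypothesis, every type is analyzable in the family of types of rank 1 [W, Section 3.4]. Now apply
Fact \ref{analyzable}.\qed

\section{Theories with exchange}
Now let $T$ be any complete theory, and let $D$ be a $\emptyset$-definable set such that
$\cl(A)=\acl(A)\cap D$ is a pregeometry on $D$. By compactness, it is a pregeometry with extension
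under the automorphism group of $\CC$. Call $D$ \emph{linear} if it has no $k$-curve with
$k\geq 2$. In this setting Theorem \ref{main} can be stated in terms of definable sets.

\begin{definition}\em
Let $A\subseteq D$ be finite, and let $(C_t\mid t\in D^m)$ be an $A$-definable family of subsets of
$D^2$. It is a \emph{normal family of plane curves} if there is $N<\omega$ such that:\\
(i) each $C_t$ has at most $N$ points on each horizontal or vertical line;\\
(ii) for each $t$ there are at most $N$ values of $t'$ with $|C_t\cap C_{t'}|>N$.\\
Its \emph{dimension} is the largest value of $\dim(t/A)$ for which $C_t$ is infinite.
\end{definition}

\begin{theorem}
If $D$ has a normal family of plane curves of dimension at least 2, then it has one of every
dimension $k\geq 2$. This happens precisely when $D$ is not linear.
\end{theorem}

\proof By Theorem \ref{main}, it is enough to show, for $k\geq 2$, that there is a normal family of
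dimension $k$ iff there is a $k$-curve.

Given a normal family, take $t$ with $\dim(t/A)=k$ and $C_t$ infinite, and take $ab\in C_t$ not
algebraic over $At$. Then $\dim(ab/At)=1$ by (i). Suppose that $B\supseteq A$ satisfies
$\dim(ab/B)=\dim(ab/Bt)=1$, but $t\not\subseteq\cl(B)$. Then $\dim(t/Bab)=\dim(t/B)>0$. Let
$t,t_1,\dots,t_{N+1}$ be independent conjugates of $t$ over $Bab$. They are distinct. Also
$\dim(ab/Btt_i)=1$ for each $i$, so each $C_t\cap C_{t_i}$ is infinite. This contradicts (ii).
Hence $(a,b;t)$ is a $k$-curve over $A$.

Conversely, let $(a,b;c)$ be a $k$-curve over $A$, and let $q(x,y,t)=\tp(abc/A)$. Suppose that
$q(x,y,c')\cup q(x,y,c'')$ has infinitely many solutions. Then it has one that is not algebraic
over $Ac'c''$, so $c''\subseteq\acl(Ac')$ by $(*)$. By compactness, some $\varphi(x,y,t)\in q$
defines a family that satisfies (ii). By Lemma \ref{basic}(3), we can strengthen $\varphi$ within
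$q$ so that (i) holds too. Strengthening it once more, we ensure that it implies $\dim(t/A)\leq k$.
The resulting family is normal and has dimension $k$.\qed

For geometric theories, Berenstein and Vassiliev [BV] showed that linearity in the sense of
definable families is equivalent to weak 1-basedness. So every geometric theory is either weakly
1-based or has normal families of plane curves of unbounded dimension.

Our last application counts types of indiscernible sequences, an idea used for simple theories in
[BFM].

\begin{corollary}
Suppose $T$ has quantifier elimination in a finite relational language. Then every
$\emptyset$-definable set $D$ in $\CC^{eq}$ on which $\acl$ has the exchange property is linear.
\end{corollary}

\proof In the real sort, the type of an indiscernible sequence is determined by its first $r$
terms, where $r\geq 2$ bounds the arities of the language. By Ramsey's theorem and compactness,
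indiscernible sequences of imaginaries lift to indiscernible sequences of real tuples. So there are
only finitely many types of indiscernible sequences in $D^2$.

Given a $k$-curve $(a,b;c)$ over $A$ with $k\geq 2$, Ramsey's theorem and compactness give an
indiscernible sequence of independent conjugates of $ab$ over $Ac$. Its first $n$ terms have
dimension $2n$ when $n\leq k$, by Lemma \ref{basic}(2). For every $n$ they have dimension at most
$n+\dim(Ac)$. So the largest $n$ for which they have dimension $2n$ is finite and at least $k$. This
number depends only on the type of the sequence. Hence $k$ is bounded, and $D$ is linear by Theorem
\ref{main}.\qed

\end{document}
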